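\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\numberwithin{equation}{section}

\title[Quasi-squares and optimal sampling]
{Quasi-squares and optimal sampling of polynomials in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\nu$ be any measure on $\R^d$ or $\C^d$ for which the polynomials of degree at most $n$ lie in $L^p(\nu)$, and let $D$ be the dimension of the subspace they form. In response to a question of Dyakonov, we show that these polynomials have quasi-squares of the same degree, up to a fixed multiplier. The construction also shows that their $L^p(\nu)$ norms can be recovered from $(1+\eps)D$ point values and, when $p\ge1$, that $(1-\eps)D$ of these values can be prescribed freely. The constants depend on neither $\nu$ nor $n$. As a consequence, every compact subset of $\C^d$ has an optimal polynomial mesh.
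\end{abstract}

\maketitle

\section{Introduction}

Fix a positive integer $d$, and write $\PP_n$ for the space of polynomials in $d$ variables, with complex coefficients, of total degree at most $n$. For a nonempty set $X\subset\C^d$ (which may lie in $\R^d$), we denote by $\PP_n(X)$ the space of their restrictions to $X$, and we put $\|f\|_X:=\sup_X|f|$. By a {\it measure} we mean a nonzero, finite, positive Borel measure. The norm or quasinorm of $L^p(\nu)$ is written $\|\cdot\|_{p,\nu}$.

How many values of a polynomial $f\in\PP_n$ must one know in order to estimate $\|f\|_{p,\nu}$? If $p$ is an even integer, the functions $|f|^p$ are polynomials in the real coordinates, of degree at most $pn$. Carath\'eodory's theorem then gives an exact quadrature formula, whose size grows with $p$. For other exponents these functions need not lie in any finite-dimensional space. One would therefore like to replace a power of $|f|$ by a majorant that has about the same size and a controlled degree.

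Such a substitute was introduced by Dyakonov \cite{D} under the name of {\it quasi-square}. For $2<p<\infty$, he associated with each polynomial $f$ of degree at most $n$ on the unit circle $\T$ another one, $g$, with $|f|^2\le|g|$ on $\T$ and $\|g\|_{p/2}\le C_p\|f\|_p^2$. He did the same in the star-invariant subspaces $K^p_\theta$ of the Hardy space, deduced an extrapolation theorem for their embeddings, and showed that the construction has no uniform counterpart at $p=2$. He also asked whether some form of it survives for polynomials in several real or complex variables.

It does, and for all measures, once we allow a multiplier that is independent of $f$. Namely, {\it if $\nu$ is a measure on $\R^d$ with support $X$, $2\le p<\infty$ and $\PP_n\subset L^p(\nu)$, then there is a function $w>0$ on $X$ such that every $f\in\PP_n$ admits a nonnegative $g\in\PP_n$ with}
$$|f|^2\le wg\ \text{ on }X,\qquad\|wg\|_{p/2,\nu}\le3^d\|f\|_{p,\nu}^2.$$
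There are similar statements for $0<p<2$ and for $\C^d$. The multiplier cannot be omitted in general, although it can on spheres.

The construction behind this fact leads to our main result, which answers the opening question. For $p\ge1$ it reads as follows. {\it Let $\nu$ be a measure on $\C^d$ with support $X$ and with $\PP_n\subset L^p(\nu)$. Put $D:=\dim\PP_n(X)$, and let $0<\eps<1$. There are a set $Y\subset X$ with $\#Y\le(1+\eps)D$ and weights $\la_y>0$ such that}
\begin{equation}\label{eqn:mz}
\|f\|_{p,\nu}\le\Big(\sum_{y\in Y}\la_y|f(y)|^p\Big)^{1/p}\le C\|f\|_{p,\nu},\qquad f\in\PP_n,
\end{equation}
{\it where $C$ depends only on $d$ and $\eps$. Moreover, $Y$ contains at least $(1-\eps)D$ points at which arbitrary data can be interpolated with a similar norm bound.} Since $C$ does not depend on $p$, we may pass to the uniform norm: {\it every compact set $K\subset\C^d$ has a subset $Y$ with $\#Y\le(1+\eps)\dim\PP_n(K)$ and}
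\begin{equation}\label{eqn:mesh}
\|f\|_K\le C(d,\eps)\,\|f\|_Y,\qquad f\in\PP_n.
\end{equation}
Clearly, neither inequality can hold with fewer points than the dimension.

Sets satisfying \eqref{eqn:mesh} with a constant independent of $n$ go back to the admissible meshes of Calvi and Levenberg \cite{CL}. Following Kro\'o \cite{K1}, they are called {\it optimal meshes} when they have $O(n^d)$ points. Kro\'o conjectured that every convex body in $\R^d$ has an optimal mesh. He proved this for $d=2$ in \cite{K2}, and Dai and Prymak \cite{DP2} proved it for all $d$. For general compact sets, the best earlier bound we know of is $O((n\log n)^d)$, obtained from Fekete points in \cite{BBCL}. We now see that no geometric hypothesis is needed to remove the logarithm.

Marcinkiewicz--Zygmund inequalities such as \eqref{eqn:mz}, with $O(D)$ nodes, are known for doubling weights on an interval \cite{MT}, for spheres \cite{MNW} and for smooth domains \cite{DP1}, among other regular settings; see the survey \cite{KKLT}. Sampling and interpolating sets of nearly critical size were found in \cite{MO} on spheres and in \cite{LO} for positive line bundles; see also \cite{BV} for reproducing kernel Hilbert spaces. The theory of arbitrary $D$-dimensional subspaces of $L^p$ comes within logarithmic factors of $D$, or better, when $1\le p\le2$ (cf. \cite{BLM, BSS}). For larger exponents it cannot help us, since such a subspace may require $cD^{p/2}$ points if $2<p<\infty$, and exponentially many if $p=\infty$; see \cite{FLM}.

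Our approach is to view $f$ as a multiplication operator from $\PP_m$ to $\PP_{n+m}$. We choose Euclidean norms on these two spaces so that the Schatten $p$-norm of this operator is comparable to $\|f\|_{p,\nu}$. The choice comes from a max-min problem, whose inner half is Lewis's change of density \cite{Le}. The outer half is solvable because of a Macaulay-type dimension inequality, which is the only property of polynomials that matters. It then remains to discretize two quadratic inequalities, and this is done by the method of Batson, Spielman and Srivastava \cite{BSS}. That method was previously applied to spaces of products by Schechtman \cite{S}, for even $p$, and by Barvinok \cite{Ba}.

Section 2 contains three auxiliary lemmas. Quasi-squares are constructed in Section 3, and the main theorem is stated in full and proved in Section 4. Section 5 treats the case $p=\infty$, and Section 6 collects examples and complements.

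One question is left open by the indirect nature of our argument. Do the Fekete points of degree $\lceil(1+\eps)n\rceil$ satisfy \eqref{eqn:mesh} on every compact set?

\section{Preliminaries}

Vectors are columns, $\ip xy:=y^*x$, and inequalities between Hermitian matrices are understood in the sense of quadratic forms. Let $X$ be a nonempty closed subset of $\C^d$. By a {\it pair} on $X$ we mean two finite-dimensional spaces $V$ and $W$ of continuous complex functions on $X$, both containing the constants. For a subspace $E\subset W$, let $VE$ be the linear span of the products $fg$ with $f\in V$ and $g\in E$. We say that the pair $(V,W)$ has {\it growth at most $\La_0$} if
\begin{equation}\label{eqn:growth}
\dim(VW/VE)\le\La_0\dim(W/E)\quad\text{for every subspace }E\subset W.
\end{equation}
Our first lemma is a weak form of Macaulay's theorem on Hilbert functions \cite{Mac}.

\begin{lem}\label{lem:mac} For all $n,m\ge0$, the pair $(\PP_n(X),\PP_m(X))$ has growth at most $\left(1+\frac n{m+1}\right)^d$. In particular,
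\begin{equation}\label{eqn:dim}
\dim\PP_{n+m}(X)\le\Big(1+\frac n{m+1}\Big)^d\dim\PP_m(X).
\end{equation}
\end{lem}

\begin{proof} The preimage in $\PP_m$ of a subspace of $\PP_m(X)$ has the same codimension as that subspace, and restriction to $X$ does not increase codimensions. We may thus assume that $X=\C^d$.

Identify $\PP_j$ with the forms of degree $j$ in $d+1$ variables, and order the monomials lexicographically. Given $E\subset\PP_m$, let $\mathcal A$ be the set of multi-indices $\alpha$, $|\alpha|=m$, that are not leading exponents of elements of $E$. Let $\mathcal B$ be the similar set for $\PP_nE\subset\PP_{n+m}$. The two codimensions in \eqref{eqn:growth} are $\#\mathcal B$ and $\#\mathcal A$. If $\beta\in\mathcal B$, $|\alpha|=m$ and $\alpha\le\beta$ coordinatewise, then $\alpha\in\mathcal A$, since otherwise multiplication by $z^{\beta-\alpha}$ would make $\beta$ a leading exponent. With $\binom\beta\alpha:=\prod_i\binom{\beta_i}{\alpha_i}$, we have
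$$\sum_{|\alpha|=m}\binom\beta\alpha=\binom{n+m}n,\qquad
\sum_{|\beta|=n+m}\binom\beta\alpha=\binom{n+m+d}n.$$
The first identity is Vandermonde's, and the second sum is the coefficient of $t^n$ in $\prod_i(1-t)^{-\alpha_i-1}=(1-t)^{-m-d-1}$. Summing $\binom\beta\alpha$ over $\mathcal A\times\mathcal B$ gives
$$\#\mathcal B\le\binom{n+m+d}n\binom{n+m}n^{-1}\#\mathcal A
=\#\mathcal A\prod_{i=1}^d\Big(1+\frac n{m+i}\Big).$$
This proves the growth bound, and \eqref{eqn:dim} is the case $E=\{0\}$.
\end{proof}

Given a pair $(V,W)$, we write $k:=\dim W$ and $N:=\dim VW$. Note that $k\le N$, because $W\subset VW$. A basis of either space will be regarded as a vector-valued function on $X$; it vanishes nowhere, since the space contains the constants. Fix bases $\phi$ of $W$ and $\psi$ of $VW$. For positive semidefinite matrices $A$ and $B$, of sizes $k$ and $N$, put
$$a_A:=\ip{A\phi}\phi,\qquad b_B:=\ip{B\psi}\psi.$$
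Fix also a basis $\{f_j\}$ of $V$, and let $h:=\sum_j|f_j|^2$.

The next lemma turns \eqref{eqn:growth} into an inequality for determinants. It is a variant of Gurvits's principle that a rank nondecreasing positive map has positive capacity \cite{Gu}.

\begin{lem}\label{lem:det} Suppose $(V,W)$ has growth at most $\La_0$. There is a $c>0$ such that, for every $A$ with $0<A\le I$, some $B>0$ satisfies
$$b_B\le h\,a_A\ \text{ on }X\qquad\text{and}\qquad\det B\ge c\,(\det A)^{\La_0}.$$
\end{lem}

\begin{proof} Call a set $\Gamma$ of $N$ index pairs $(i,j)$ {\it admissible} if, for each $s=1,\dots,k$, at most $\La_0s$ of its members have $i\le s$. For a unitary $k\times k$ matrix $Q$, let $e_1,\dots,e_k$ be the entries of $Q\phi$. Define the $N\times N$ matrix $G=G(Q,\Gamma)$ by $(e_if_j)_{(i,j)\in\Gamma}=G\psi$.

For each $Q$ there is an admissible $\Gamma$ with $\det G\ne0$. Indeed, let $E_s$ be the span of $\{e_i:i>s\}$, so that
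$$\{0\}=VE_k\subset VE_{k-1}\subset\dots\subset VE_0=VW.$$
Extend a basis of $VE_s$ to one of $VE_{s-1}$ by adding products $e_sf_j$, successively for $s=k,\dots,1$. The number of chosen products with $i\le s$ is $\dim(VW/VE_s)\le\La_0s$.

The maximum of $|\det G(Q,\Gamma)|^2$ over admissible $\Gamma$ is thus a positive continuous function on the unitary group. Let $c>0$ be its minimum.

Now write $A=Q^*\diag(t_i)Q$ with $0<t_1\le\dots\le t_k\le1$, so that $a_A=\sum_it_i|e_i|^2$. Choose an admissible $\Gamma$ with $|\det G|^2\ge c$, and set $B:=G^*\diag(t_i)_{(i,j)\in\Gamma}\,G$. Then
$$b_B=\sum_{(i,j)\in\Gamma}t_i|e_if_j|^2\le h\,a_A,\qquad\det B\ge c\prod_{(i,j)\in\Gamma}t_i.$$
Finally, with $t_{k+1}:=1$ and $\theta_s:=\log(t_{s+1}/t_s)\ge0$, we have
$$\sum_{(i,j)\in\Gamma}\log\frac1{t_i}=\sum_{s=1}^k\theta_s\,\#\{(i,j)\in\Gamma:i\le s\}
\le\La_0\sum_{s=1}^ks\theta_s=\La_0\log\frac1{\det A}.$$
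This gives the required bound for $\det B$.
\end{proof}

The constant $c$ will serve only to show that certain extrema are attained. It enters none of our final estimates.

The last lemma is the sparsification theorem of \cite{BSS}, in the two-space form due to Boutsidis, Drineas and Magdon-Ismail \cite{BDM}. We reproduce the argument, since we need it for complex vectors and general measures.

\begin{lem}\label{lem:bss} Let $\si$ be a measure on $X$, and let $u:X\to\C^k\setminus\{0\}$ and $v:X\to\C^N$ be bounded Borel maps with $\int uu^*d\si\le I$ and $\int vv^*d\si=I$. For each integer $R>N$, there is a measure $\si'$ carried by at most $R$ points of $X$ such that
$$\int uu^*d\si'\le\ka^2I,\qquad\int vv^*d\si'\ge I,\qquad\text{where }\ \ka:=\frac{\sqrt R+\sqrt k}{\sqrt R-\sqrt N}.$$
\end{lem}

\begin{proof} Put $r:=\sqrt{k/R}$ and $s:=\sqrt{N/R}<1$, so that $\ka=(1+r)/(1-s)$. Suppose that matrices $P$ and $Q$, of sizes $k$ and $N$, satisfy
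\begin{equation}\label{eqn:barrier}
P>0,\quad Q>0,\quad\tr P^{-1}\le r/\ka,\quad\tr Q^{-1}\le s.
\end{equation}
Then $P_1:=P+\ka I$ and $Q_1:=Q-I$ are positive definite. Let $\Delta:=\tr(Q_1^{-1}-Q^{-1})$ and
$$\mathcal U:=\frac{\ip{P_1^{-2}u}u}{\tr(P^{-1}-P_1^{-1})}+\ip{P_1^{-1}u}u,\qquad
\mathcal L:=\frac{\ip{Q_1^{-2}v}v}{\Delta}-\ip{Q_1^{-1}v}v.$$
Since $P^{-1}-P_1^{-1}\ge\ka P_1^{-2}$, we have $\int\mathcal U\,d\si\le(1+r)/\ka=1-s$. If $q_i$ are the eigenvalues of $Q$, the Cauchy--Schwarz inequality and the bound $\sum q_i^{-1}\le1$ give
$$\Delta^2=\Big(\sum_i\frac1{q_i(q_i-1)}\Big)^2\le\sum_i\frac1{q_i(q_i-1)^2}=\tr Q_1^{-2}-\Delta.$$
Hence $\int\mathcal L\,d\si\ge1+\Delta-\tr Q_1^{-1}\ge1-s$. Consequently, $0<\mathcal U(x)\le\mathcal L(x)$ at some $x\in X$.

Put $t:=1/\mathcal U(x)$, and evaluate $u$ and $v$ at $x$. Then $t\ip{P_1^{-1}u}u<1$, so $P_1-tuu^*>0$. By the Sherman--Morrison formula,
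\begin{align*}
\tr(P_1-tuu^*)^{-1}&=\tr P_1^{-1}+\frac{\ip{P_1^{-2}u}u}{t^{-1}-\ip{P_1^{-1}u}u}=\tr P^{-1},\\
\tr(Q_1+tvv^*)^{-1}&=\tr Q_1^{-1}-\frac{\ip{Q_1^{-2}v}v}{t^{-1}+\ip{Q_1^{-1}v}v}\le\tr Q^{-1}.
\end{align*}
Thus $P_1-tuu^*$ and $Q_1+tvv^*$ again satisfy \eqref{eqn:barrier}.

Start with $P=\ka RrI$ and $Q=RsI$, and perform this step $R$ times. The resulting points and weights satisfy $\sum tuu^*\le\ka R(1+r)I$ and $\sum tvv^*\ge R(1-s)I$. It remains to divide the weights by $R(1-s)$.
\end{proof}

\section{Quasi-squares}

Let $\Sigma_n$ be the set of finite sums $\sum_j|q_j|^2$, where the $q_j$ are polynomials of degree at most $n/2$. On $\R^d$, such a sum is a nonnegative element of $\PP_n$. On $\T$, it is the modulus of an element of $\PP_n$. From now on, we write
$$\ga=\ga(p):=\max(1,2/p).$$

\begin{thm}\label{thm:qs} Let $0<p<\infty$, and let $\nu$ be a measure on $\C^d$ with support $X$ such that $\PP_n\subset L^p(\nu)$. There exist a continuous function $w>0$ on $X$ and a map $S:\PP_n\to\Sigma_n$ such that, for all $f\in\PP_n$ and $c\in\C$, we have $S(cf)=|c|^2Sf$,
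$$|f|^2\le w\,Sf\ \text{ on }X,\qquad\text{and}\qquad
\|w\,Sf\|_{p/2,\nu}\le\big(1+2\lceil2/p\rceil\big)^{\ga d}\,\|f\|_{p,\nu}^2.$$
In particular, the constant is $3^d$ when $p\ge2$.
\end{thm}

The proof has two ingredients, both of which will be used again. With bases $\xi$ of $W$ and $\eta$ of $VW$, we associate the functions
\begin{equation}\label{eqn:uv}
u:=\frac\xi{|\xi|},\qquad v:=\frac\eta{|\eta|},\qquad\rho:=\frac{|\eta|}{|\xi|}.
\end{equation}

\begin{prop}\label{prop:bal} Let $0<p<\infty$, and let $\nu$ be a measure with support $X$. Suppose that $(V,W)$ is a pair on $X$ of growth at most $\La_0$, that $V\subset L^p(\nu)$, and that $\La>\La_0$. Then $\xi$ and $\eta$ can be chosen so that the measure $d\si:=\rho^pd\nu$ satisfies
\begin{equation}\label{eqn:bal}
\int uu^*d\si\le\La I,\qquad\int vv^*d\si=I.
\end{equation}
\end{prop}

\begin{proof} For $0<A\le I$ and $B>0$, define
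$$J(A,B):=\frac2p\int\Big(\frac{b_B}{a_A}\Big)^{p/2}d\nu-\log\det B+\La\log\det A.$$
We shall minimize in $B$ and then maximize in $A$.

The entries of $\psi$ are linear combinations of the products $f_j\phi_i$, so $|\psi|^2\le\text{const}\cdot h|\phi|^2$. Since $h^{p/2}\in L^1(\nu)$, the integral is finite and depends continuously on $A>0$ and $B\ge0$. It is positive if $B\ne0$, because $X$ is the support of $\nu$. By homogeneity, compactness and the inequality $a_A\le a_I$, there is a $c_1>0$ with
\begin{equation}\label{eqn:coer}
J(A,B)\ge c_1\|B\|^{p/2}-\log\det B+\La\log\det A.
\end{equation}
The function $c_1\|B\|^{p/2}-\log\det B$ has compact sublevel sets in the cone $\{B>0\}$. Therefore $J(A,\cdot)$ attains its minimum, which we denote by $j(A)$.

The minimizer is unique. Indeed, two minimizers $B_0$ and $B_1$ can be diagonalized simultaneously, so they lie on a curve $B_t=G^*\diag(e^{ts_i})G$ with $G$ invertible and $s_i\in\R$. Write $b_t:=b_{B_t}=\sum_ie^{ts_i}|g_i|^2$, where the $g_i$ are the entries of $G\psi$. Then
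$$b_{1/2}^{p/2}\le(b_0b_1)^{p/4}\le\tfrac12\big(b_0^{p/2}+b_1^{p/2}\big),$$
while $\log\det B_t$ is affine in $t$. Minimality forces equality throughout, $\nu$-almost everywhere. Hence $b_0=b_{1/2}=b_1$ on $X$, and
$$\sum_i(e^{s_i/2}-1)^2|g_i|^2=b_0-2b_{1/2}+b_1=0.$$
No $g_i$ vanishes identically, so all the $s_i$ are zero and $B_0=B_1$. We denote the minimizer by $B(A)$.

Testing $J(A,\cdot)$ on the matrix supplied by Lemma \ref{lem:det}, we get
$$j(A)\le\frac2p\int h^{p/2}d\nu-\log c+(\La-\La_0)\log\det A.$$
Thus $j(A)\to-\infty$ as $\det A\to0$. Also, $j$ is upper semicontinuous, being an infimum of continuous functions. It follows that $j$ attains its maximum on $\{0<A\le I\}$. Fix a maximizer $A$, and put
$$B:=B(A),\qquad\xi:=A^{1/2}\phi,\qquad\eta:=B^{1/2}\psi.$$
Then $\rho^2=b_B/a_A$.

Let $e\in\C^N$ be a unit vector. Replacing $B$ by $B^{1/2}(I+tee^*)B^{1/2}$ multiplies $b_B$ by $1+t|\ip ve|^2$ and $\det B$ by $1+t$. The derivative of $J$ at $t=0$ must vanish, so $\int|\ip ve|^2d\si=1$. This is the second relation in \eqref{eqn:bal}.

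Now let $e\in\C^k$ be a unit vector. For $0<t\le\frac12$, put $A_t:=A^{1/2}(I-tee^*)A^{1/2}$ and $B^t:=B(A_t)$. Since $0<A_t\le I$, we have
\begin{equation}\label{eqn:chain}
J(A_t,B^t)=j(A_t)\le j(A)\le J(A,B^t).
\end{equation}
By \eqref{eqn:coer} and \eqref{eqn:chain}, the matrices $B^t$ stay in a compact subset of $\{B>0\}$, and each of their limit points $B'$ as $t\to0$ satisfies $J(A,B')\le j(A)$. Uniqueness gives $B^t\to B$.

We have $a_{A_t}=(1-t|\ip ue|^2)a_A$, and $(1-x)^{-p/2}\ge1+px/2$ for $0\le x<1$. Comparing the two ends of \eqref{eqn:chain}, we therefore obtain
$$t\int\Big(\frac{b_{B^t}}{a_A}\Big)^{p/2}|\ip ue|^2d\nu+\La\log(1-t)\le0.$$
Dividing by $t$ and letting $t\to0$ yields $\int|\ip ue|^2d\si\le\La$, as required.
\end{proof}

For $f\in V$, the entries of $f\xi$ belong to $VW$. Hence there is a unique $k\times N$ matrix $M_f$ with $f\xi=M_f\eta$, or equivalently,
\begin{equation}\label{eqn:eig}
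M_fv=(f/\rho)\,u\quad\text{on }X.
\end{equation}
Put $T_f:=(M_fM_f^*)^{1/2}$. Our second ingredient is in the spirit of Berezin's inequalities for symbols of operators \cite{Be}.

\begin{lem}\label{lem:trace} Let $f\in V$ and $0<q<\infty$.

{\rm (a)} We have $|f/\rho|^q\le\ip{T_f^qu}u$ everywhere on $X$.

{\rm (b)} If a measure $\tau$ on $X$ satisfies $\int uu^*d\tau\le LI$ and $\int vv^*d\tau\ge I$, then
$$L^{1-\max(1,q/2)}\tr T_f^q\le\int|f/\rho|^qd\tau\le\int\ip{T_f^qu}u\,d\tau\le L\tr T_f^q.$$
\end{lem}

\begin{proof} Write $F:=f/\rho$, $M:=M_f$ and $T:=T_f$.

(a) Since $|v|=1$, \eqref{eqn:eig} gives $T^2\ge Mvv^*M^*=|F|^2uu^*$. If $q\le2$, the function $x^{q/2}$ is operator monotone. As $uu^*$ is a projection, it follows that $T^q\ge|F|^quu^*$. If $q>2$, Jensen's inequality gives $\ip{T^qu}u\ge\ip{T^2u}u^{q/2}\ge|F|^q$.

(b) The second inequality follows from (a), and the third from the hypothesis on $u$. Consider the first. If $q\le2$, then Jensen's inequality and \eqref{eqn:eig} show that
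$$\tr T^q=\tr(M^*M)^{q/2}\le\int\ip{(M^*M)^{q/2}v}v\,d\tau\le\int|Mv|^qd\tau=\int|F|^qd\tau.$$
If $q>2$, we use the inequality $T^2\le\int Mvv^*M^*d\tau=\int|F|^2uu^*d\tau$. Let $\{e_i\}$ be an orthonormal basis with $Te_i=t_ie_i$. Since $\int|\ip u{e_i}|^2d\tau\le L$, H\"older's inequality gives
$$t_i^q\le\Big(\int|F|^2|\ip u{e_i}|^2d\tau\Big)^{q/2}\le L^{q/2-1}\int|F|^q|\ip u{e_i}|^2d\tau.$$
We conclude by summing over $i$.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm:qs}.} Put $s:=\lceil2/p\rceil$, $r:=2/s$ and $m:=\lfloor n/(2s)\rfloor$. Then $r\le p$ and $n/(m+1)<2s$. By Lemma \ref{lem:mac}, we may apply Proposition \ref{prop:bal} with $V=\PP_n(X)$, $W=\PP_m(X)$ and $\La=(1+2s)^d$. Extend the entries of $\xi$ to polynomials in $\PP_m$, and define
$$Sf:=\big|T_f^{r/2}\xi\big|^{2s},\qquad w:=\rho^2|\xi|^{-2s}.$$
Then $Sf\in\Sigma_n$, because $sm\le n/2$. Also $S(cf)=|c|^2Sf$, because $T_{cf}=|c|T_f$. Lemma \ref{lem:trace}(a) gives
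$$w\,Sf=\rho^2\ip{T_f^ru}u^s\ge|f|^2.$$
Using Jensen's inequality and then Lemma \ref{lem:trace}(b), we get
\begin{align*}
\int(w\,Sf)^{p/2}d\nu&=\int\ip{T_f^ru}u^{p/r}d\si\le\int\ip{T_f^pu}u\,d\si\\
&\le\La\tr T_f^p\le\La^{\max(1,p/2)}\int|f|^pd\nu.
\end{align*}
Raising this to the power $2/p$ gives the stated estimate. \qed

\section{Main result}

For a discrete measure $\la$, we write $\la_y:=\la(\{y\})$.

\begin{thm}\label{thm:main} Given $d$ and $0<\eps<1$, there is a constant $C=C(d,\eps)$ with the following property. Let $0<p<\infty$ and $n\ge0$, let $\nu$ be a measure on $\C^d$ with support $X$ such that $\PP_n\subset L^p(\nu)$, and put $D:=\dim\PP_n(X)$.

{\rm (A)} There is a measure $\la$, carried by at most $CD$ points of $X$, such that
$$\|f\|_{p,\nu}\le\|f\|_{p,\la}\le(1+\eps)^\ga\|f\|_{p,\nu},\qquad f\in\PP_n.$$

{\rm (B)} There is a measure $\la$, whose support $Y\subset X$ has at most $(1+\eps)D$ points, such that
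$$\|f\|_{p,\nu}\le\|f\|_{p,\la}\le C^\ga\|f\|_{p,\nu},\qquad f\in\PP_n.$$

{\rm (C)} If $p\ge1$, the measure in {\rm (B)} can be chosen so that, in addition, the following holds. There are a set $Z\subset Y$ with $\#Z\ge(1-\eps)D$ and polynomials $\ell_z\in\PP_n$ $(z\in Z)$ such that $\ell_z(z')=\de_{zz'}$ for $z,z'\in Z$, and
\begin{equation}\label{eqn:interp}
\Big\|\sum_{z\in Z}c_z\ell_z\Big\|_{p,\nu}\le C\Big(\sum_{z\in Z}\la_z|c_z|^p\Big)^{1/p}
\end{equation}
for all complex numbers $c_z$.
\end{thm}

Parts (A) and (B) come from a single statement about pairs.

\begin{prop}\label{prop:samp} Under the hypotheses of Proposition \ref{prop:bal}, let $R$ be an integer greater than $N=\dim VW$. There is a measure $\la$, carried by at most $R$ points of $X$, such that
$$\|f\|_{p,\nu}\le\|f\|_{p,\la}\le\left(\La\,\frac{\sqrt R+\sqrt N}{\sqrt R-\sqrt N}\right)^{\ga}\|f\|_{p,\nu},\qquad f\in V.$$
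\end{prop}

\begin{proof} Take $u$, $v$, $\rho$ and $\si$ from Proposition \ref{prop:bal}, and apply Lemma \ref{lem:bss} to $\La^{-1/2}u$ and $v$. We obtain a measure $\si'$, carried by at most $R$ points, with
$$\int uu^*d\si'\le LI,\qquad\int vv^*d\si'\ge I,\qquad L:=\La\ka^2.$$
Put $d\nu':=\rho^{-p}d\si'$ and $\mu:=\max(1,p/2)$. Applied to $\si$ and to $\si'$, Lemma \ref{lem:trace}(b) gives
$$\La^{1-\mu}\tr T_f^p\le\|f\|_{p,\nu}^p\le\La\tr T_f^p,\qquad
L^{1-\mu}\tr T_f^p\le\|f\|_{p,\nu'}^p\le L\tr T_f^p,$$
with the same matrix $T_f$ in both. The measure $\la:=\La L^{\mu-1}\nu'$ therefore satisfies
$$\|f\|_{p,\nu}^p\le\|f\|_{p,\la}^p\le(\La L)^\mu\|f\|_{p,\nu}^p.$$
It remains to note that $(\La L)^{\mu/p}=(\La\ka)^\ga$ and $k\le N$.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm:main}.} In (A) and (B) we apply Proposition \ref{prop:samp} with $V=\PP_n(X)$ and $W=\PP_m(X)$. By \eqref{eqn:dim}, with the roles of $n$ and $m$ exchanged,
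$$N\le\Big(1+\frac m{n+1}\Big)^dD.$$

(A) Define $\de>0$ by $(1+\de)^d=\sqrt{1+\eps}$, and put $m:=\lfloor n/\de\rfloor$. Then $n/(m+1)<\de$, so Lemma \ref{lem:mac} allows us to take $\La=\sqrt{1+\eps}$. Also, $N\le(1+1/\de)^dD$. Now let $R:=i^2N$, where $i\ge2$ is the least integer with $(i+1)/(i-1)\le\sqrt{1+\eps}$. The proposition gives (A).

\smallskip (B) This time, define $\de$ by $(1+\de)^d=1+\eps/4$, and put $m:=\lfloor\de n\rfloor$. We may take $\La=(1+1/\de)^d$, and we have $N\le(1+\eps/4)D$. With $R:=\lceil(1+\eps/2)D\rceil$, the proposition yields a measure $\la'$ that obeys the required norm inequalities. If $D\ge2/\eps$, then $R\le(1+\eps)D$ and we are done.

If $D<2/\eps$, then $R\le D+1\le3/\eps$. The vectors $((\la'_y)^{1/p}f(y))_y$, with $f\in\PP_n$ and $y$ ranging over the support of $\la'$, form a $D$-dimensional space. Fix a basis of it, and choose a set $Y$ of $D$ coordinates whose minor has the largest modulus. By Cramer's rule, on this space every coordinate is a linear combination of those in $Y$, with coefficients of modulus at most $1$. Hence
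$$\|f\|_{p,\la'}\le R^{1+1/p}\|f\|_{p,\la'|_Y}\le R^{2\ga}\|f\|_{p,\la'|_Y},$$
and $\la:=R^{2\ga p}\la'|_Y$ has the desired properties.

\smallskip (C) Put $\de:=\eps/(2d+2)$, and let $\la$ and $Y$ be given by (B) with $\de$ in place of $\eps$. Then $\dim\PP_n(Y)=D\le\#Y$, and it suffices to prove \eqref{eqn:interp} with $\|\cdot\|_{p,\la}$ on the left. We now work on the finite set $Y$, with $m:=\lfloor\de n\rfloor$ and the pair
$$V:=\PP_{n-2m}(Y),\qquad W:=\PP_m(Y),\qquad VW=\PP_{n-m}(Y).$$
By Lemma \ref{lem:mac}, it has growth at most $\La_0$ for some $\La_0<\La:=(1+1/\de)^d$. By \eqref{eqn:dim}, its dimension $N=\dim VW$ is at least $(1-\de)^dD\ge(1-d\de)D$. Thus
\begin{equation}\label{eqn:excess}
0\le\#Y-N\le(d+1)\de D=\eps D/2.
\end{equation}

{\it Step 1: choosing the bases.} For $0<A\le I$ and $B>0$, let
$$\Phi:=\int(a_Ab_B)^{p/2}d\la,\qquad\mathcal J(A,B):=\frac2p\Phi-\log\det B-\La\log\det A.$$
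We claim that $\mathcal J$ attains its minimum. The constants $C_1,C_2,\dots$ in this step may depend on everything except $A$ and $B$.

Choose $N$ points $y_i\in Y$ for which the vectors $\psi(y_i)$ are linearly independent. Hadamard's inequality, applied to the Gram matrix of the vectors $B^{1/2}\psi(y_i)$, gives $\det B\le C_1\prod_ib_B(y_i)$ for every $B>0$. Using this also for the matrix provided by Lemma \ref{lem:det}, we get $(\det A)^{\La_0}\le C_2\prod_ia_A(y_i)$. Hence
$$\det B\,(\det A)^{\La_0}\le C_1C_2\prod_ia_A(y_i)b_B(y_i)\le C_3\Phi^{2N/p},$$
and so
$$\mathcal J(A,B)\ge\frac2p(\Phi-N\log\Phi)-\log C_3+(\La-\La_0)\log\frac1{\det A}.$$
On a sublevel set of $\mathcal J$, therefore, $\Phi$ is bounded and $\det A$ is bounded away from zero. It follows that $a_A$ is bounded below on $Y$, so $b_B$ is bounded on $Y$, and $B$ is bounded. Finally, $\det B$ is bounded away from zero, since $-\log\det B\le\mathcal J$. The sublevel sets are thus compact, which proves the claim.

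At a minimum point $(A,B)$, put $\xi:=A^{1/2}\phi$ and $\eta:=B^{1/2}\psi$, and define $u$ and $v$ by \eqref{eqn:uv}. Let $\omega:=|\xi||\eta|$ and $\tau_y:=\omega(y)^p\la_y$. The derivative of $\mathcal J$ at $t=0$ vanishes along $B^{1/2}(I+tee^*)B^{1/2}$, and it is nonnegative along $A^{1/2}(I-tee^*)A^{1/2}$, $t\ge0$. Since the unit vectors $e$ are arbitrary, this means that
\begin{equation}\label{eqn:frames}
\sum_{y\in Y}\tau_y\,v(y)v(y)^*=I,\qquad\sum_{y\in Y}\tau_y\,u(y)u(y)^*\le\La I.
\end{equation}

{\it Step 2: choosing the points.} This step is a case of the Bourgain--Tzafriri restricted invertibility principle \cite{BT}, which we deduce from Lemma \ref{lem:bss}. Define $\mathcal T:\C^Y\to\C^N$ by $\mathcal Tc:=\sum_yc_y\sqrt{\tau_y}\,v(y)$, and let $P_H$ be the orthogonal projection onto $H:=\ker\mathcal T$. By \eqref{eqn:frames}, $\mathcal T\mathcal T^*=I$. Hence $\dim H=\#Y-N$ and $|\mathcal Tc|^2=|c|^2-|P_Hc|^2$.

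We shall find a set $Z\subset Y$ with $\#Z\ge(1-\eps)D$ such that
\begin{equation}\label{eqn:riesz}
|c|\le\ka_0|\mathcal Tc|\ \text{ for all $c$ supported on }Z,\qquad\ka_0:=\frac{1+2/\sqrt\eps}{1-1/\sqrt2}.
\end{equation}
If $H=\{0\}$, take $Z=Y$. Otherwise, \eqref{eqn:excess} shows that $R:=\lfloor\eps D\rfloor$ satisfies $R\ge2\dim H$ and $R\ge\eps D/2\ge\eps\,\#Y/4$. Apply Lemma \ref{lem:bss} to the counting measure on $Y$ and the maps $y\mapsto e_y\in\C^Y$ and $y\mapsto P_He_y\in H$, where $\{e_y\}$ is the standard basis. The corresponding $\ka$ is at most $\ka_0$. We obtain a set $Y_0$ of at most $R$ points, carrying weights $\si'_y\le\ka_0^2$, such that
$$|x|^2\le\sum_{y\in Y_0}\si'_y|x_y|^2\le\ka_0^2\sum_{y\in Y_0}|x_y|^2,\qquad x\in H.$$
Put $Z:=Y\setminus Y_0$, so that $\#Z\ge D-R\ge(1-\eps)D$. If $c$ is supported on $Z$ and $x$ is a unit vector in $H$, then $|\ip cx|^2\le(1-\ka_0^{-2})|c|^2$. Thus $|P_Hc|^2\le(1-\ka_0^{-2})|c|^2$, which is \eqref{eqn:riesz}.

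By \eqref{eqn:riesz}, we have $\sqrt{\tau_z}\ge1/\ka_0$ for $z\in Z$. Also, the restriction of $\mathcal T$ to $\C^Z$ has a left inverse of norm at most $\ka_0$. In other words, there are vectors $g_z\in\C^N$ with
\begin{equation}\label{eqn:dual}
\sqrt{\tau_{z'}}\,\ip{v(z')}{g_z}=\de_{zz'}\ \ (z,z'\in Z),\qquad\sum_{z\in Z}|\ip x{g_z}|^2\le\ka_0^2|x|^2\ \ (x\in\C^N).
\end{equation}
In particular, $|g_z|\le\ka_0$.

{\it Step 3: the interpolating polynomials.} As in \cite{MO, LO}, we multiply the dual functions by a kernel of low degree. Set
$$\ell_z(y):=\frac{\sqrt{\tau_z}}{\omega(z)}\,\ip{\xi(y)}{u(z)}\,\ip{\eta(y)}{g_z}.$$
The two factors depending on $y$ have degrees at most $m$ and $n-m$, so $\ell_z$ extends to an element of $\PP_n$. By \eqref{eqn:dual}, $\ell_z(z')=\de_{zz'}$ on $Z$. Consider the kernel
$$\mathcal K(y,z):=\frac{\omega(z)}{\omega(y)}\,\ell_z(y)=\sqrt{\tau_z}\,\ip{u(y)}{u(z)}\,\ip{v(y)}{g_z}.$$
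The Cauchy--Schwarz inequality, together with \eqref{eqn:frames} and \eqref{eqn:dual}, gives
$$\sum_{z\in Z}|\mathcal K(y,z)|\le\ka_0\sqrt\La,\qquad
\sum_{y\in Y}\tau_y|\mathcal K(y,z)|\le\ka_0\sqrt{\La\tau_z}\le\ka_0^2\sqrt\La\,\tau_z.$$
By Schur's test, the matrix $\mathcal K$ maps $L^p(\tau|_Z)$ into $L^p(\tau)$ with norm at most $\ka_0^2\sqrt\La$. Applying it to the numbers $c_z/\omega(z)$, and recalling that $\tau_y=\omega(y)^p\la_y$, we arrive at
$$\Big\|\sum_{z\in Z}c_z\ell_z\Big\|_{p,\la}\le\ka_0^2\sqrt\La\,\Big(\sum_{z\in Z}\la_z|c_z|^p\Big)^{1/p}.$$
Both $\ka_0$ and $\La$ depend only on $d$ and $\eps$, so (C) is proved. \qed

\section{The endpoint case}

None of the constants in Theorem \ref{thm:main} changes as $p$ ranges over $[2,\infty)$. This is enough to reach $p=\infty$.

\begin{thm}\label{thm:mesh} Given $d$ and $0<\eps<1$, there is a constant $C=C(d,\eps)$ with the following property. Let $K\subset\C^d$ be a nonempty compact set, let $n\ge0$, and put $D:=\dim\PP_n(K)$.

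{\rm (A)} There is a set $Y\subset K$ with $\#Y\le CD$ such that $\|f\|_K\le(1+\eps)\|f\|_Y$ for all $f\in\PP_n$.

{\rm (B)} There is a set $Y\subset K$ with $\#Y\le(1+\eps)D$ such that $\|f\|_K\le C\|f\|_Y$ for all $f\in\PP_n$.

{\rm (C)} The set in {\rm (B)} can be chosen to contain a subset $Z$, with $\#Z\ge(1-\eps)D$, for which there are polynomials $\ell_z\in\PP_n$ satisfying
$$\ell_z(z')=\de_{zz'}\ \ (z,z'\in Z),\qquad\sum_{z\in Z}|\ell_z|\le C\ \text{ on }K.$$
\end{thm}

\begin{proof} Define $\de>0$ by $(1+\de)^3=1+\eps$. The unit ball of $\PP_n(K)$ is equicontinuous, so there is a finite set $X\subset K$ with $\|f\|_K\le(1+\de)\|f\|_X$ for all $f\in\PP_n$. In particular, $\dim\PP_n(X)=D$. Let $\nu$ be the counting measure on $X$, and choose $p\ge2$ so large that $(\#X)^{1/p}\le1+\de$.

Suppose that a measure $\la$ with support $Y\subset X$ satisfies $\|f\|_{p,\nu}\le\|f\|_{p,\la}\le C_0\|f\|_{p,\nu}$ on $\PP_n$. Taking $f=1$ gives $\la(Y)^{1/p}\le C_0(1+\de)$. Hence, for every $f\in\PP_n$,
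$$\|f\|_K\le(1+\de)\|f\|_{p,\nu}\le(1+\de)\|f\|_{p,\la}\le C_0(1+\de)^2\|f\|_Y.$$
Parts (A) and (B) now follow from the corresponding parts of Theorem \ref{thm:main}, the former being applied with $\de$ in place of $\eps$.

For (C), let $C_0$ be the constant of Theorem \ref{thm:main}, and suppose that $|c_z|\le1$ for all $z\in Z$. Then \eqref{eqn:interp} yields
$$\Big\|\sum_{z\in Z}c_z\ell_z\Big\|_K\le(1+\de)\,C_0\,\la(Y)^{1/p}\le(1+\de)^2C_0^2.$$
Taking the supremum over such $c_z$ at each point of $K$, we get the bound for $\sum|\ell_z|$.
\end{proof}

Since $D\le\binom{n+d}d$, every compact set in $\R^d$ or $\C^d$ has an optimal mesh. One cannot take $\eps=0$ in (B) or (C). Indeed, for $K=[-1,1]$ this would give Lagrange interpolation operators of uniformly bounded norm, contrary to Faber's theorem.

\section{Discussion}

We close with some remarks on the scope of these results.

\smallskip (1) The multiplier $w$ in Theorem \ref{thm:qs} is needed in general. For the Gaussian measure on $\R$ and $f(x)=x^n$ with $n\ge1$, no polynomial of degree at most $n$ dominates $|f|^2$.

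On the other hand, let $\nu$ be the normalized surface measure on the unit sphere of $\R^d$, or on $\T$. Take $\xi$ and $\eta$ to be orthonormal bases in $L^2(\nu)$. Rotation invariance gives $|\xi|^2=k$ and $|\eta|^2=N$. After multiplying $\xi$ by a constant so that $\rho^p=N$, we have \eqref{eqn:bal} with $\La=N/k\le\La_0$. The multiplier is then constant and can be absorbed into $S$. Thus quasi-squares in the original sense of \cite{D} exist on all spheres, for every $0<p<\infty$.

\smallskip (2) Let $\theta$ be a Blaschke product of degree $n+1$, with denominator $q$. Then $K^p_\theta$ consists of the functions $P/q$ with $P\in\PP_n$, so our theorems apply to it with $d\nu=|q|^{-p}\,|d\zeta|$ on $\T$. In particular, Theorem \ref{thm:qs} provides a weight $w_\theta>0$ such that every $f\in K^2_\theta$ has a $g\in K^1_\theta$ with
$$|f|^2\le w_\theta|g|\ \text{ on }\T,\qquad\|w_\theta g\|_1\le3\|f\|_2^2.$$
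Here $g=z^{\lfloor n/2\rfloor}(SP)/q$ for $f=P/q$, and $w_\theta=w/|q|$. Without a weight, no absolute constant will do, even when $\theta$ has degree two; see \cite[Theorem 4.1]{D} and the remark following its proof. For finite Blaschke products, then, a change of density repairs the endpoint failure found there.

\smallskip (3) The extrapolation phenomenon of \cite{D} also has a counterpart here. The hypotheses of Lemma \ref{lem:trace}(b) are quadratic, while its conclusion holds for all exponents. Consequently, the measures $\si$ and $\si'$ in the proof of Proposition \ref{prop:samp} define equivalent $L^q$ norms on $\{f/\rho:f\in V\}$ for every $0<q<\infty$ at once, with constants depending only on $\La$, $\ka$ and $q$.

\smallskip (4) The constant in the sampling inequality can be made independent of $d$. For $n\ge1$, take $m=dn$, $\La=e$ and $R=4N$ in Proposition \ref{prop:samp}. Then $N\le\binom{n+dn+d}d\le(3en)^d$. Thus $4(9n)^d$ points suffice for \eqref{eqn:mz}, with $C=9$, whenever $p\ge2$. The proof of Theorem \ref{thm:mesh} gives the same for \eqref{eqn:mesh}.

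\smallskip (5) Proposition \ref{prop:samp} is not limited to spaces defined by total degree. Let $Q\subset\Z^d$ be a finite set with $0\in Q$ and $\#(Q+Q)\le\alpha\,\#Q$. The Pl\"unnecke--Ruzsa inequalities and Ruzsa's covering lemma (see \cite{TV}) give $\#(Q-Q)\le\alpha^2\#Q$ and $Q+Q-Q\subset F+Q-Q$ for some set $F$ with $\#F\le\alpha^4$.

Let $V$ and $W$ consist of the trigonometric polynomials with spectra in $Q\cup F$ and $Q-Q$, restricted to the support of a measure $\nu$ on $\T^d$. Then $VW=\sum_{\beta\in F}z^\beta W$. Hence the pair has growth at most $\alpha^4$, and $N\le\alpha^6\#Q$. It follows that, whatever $\nu$ and $d$ are, the $L^p(\nu)$ norm of a trigonometric polynomial with spectrum in $Q$ can be recovered from $4\alpha^6\#Q$ values, to within a factor of $(4\alpha^4)^\ga$.

\begin{thebibliography}{99}

\bibitem{Ba} A. Barvinok, {\it Thrifty approximations of convex bodies by polytopes}, Int. Math. Res. Not. IMRN (2014), 4341--4356.

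\bibitem{BSS} J. Batson, D. A. Spielman and N. Srivastava, {\it Twice-Ramanujan sparsifiers}, SIAM J. Comput. {\bf 41} (2012), 1704--1721.

\bibitem{Be} F. A. Berezin, {\it Covariant and contravariant symbols of operators}, Math. USSR-Izv. {\bf 6} (1972), 1117--1151.

\bibitem{BBCL} T. Bloom, L. Bos, J.-P. Calvi and N. Levenberg, {\it Polynomial interpolation and approximation in $\C^d$}, Ann. Polon. Math. {\bf 106} (2012), 53--81.

\bibitem{BLM} J. Bourgain, J. Lindenstrauss and V. Milman, {\it Approximation of zonoids by zonotopes}, Acta Math. {\bf 162} (1989), 73--141.

\bibitem{BT} J. Bourgain and L. Tzafriri, {\it Invertibility of ``large'' submatrices with applications to the geometry of Banach spaces and harmonic analysis}, Israel J. Math. {\bf 57} (1987), 137--224.

\bibitem{BDM} C. Boutsidis, P. Drineas and M. Magdon-Ismail, {\it Near-optimal column-based matrix reconstruction}, SIAM J. Comput. {\bf 43} (2014), 687--717.

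\bibitem{BV} M. Bownik and J. T. van Velthoven, {\it Riesz sequences near the critical density}, arXiv:2609.21589.

\bibitem{CL} J.-P. Calvi and N. Levenberg, {\it Uniform approximation by discrete least squares polynomials}, J. Approx. Theory {\bf 152} (2008), 82--100.

\bibitem{DP1} F. Dai and A. Prymak, {\it $L^p$-Bernstein inequalities on $C^2$-domains and applications to discretization}, Trans. Amer. Math. Soc. {\bf 375} (2022), 1933--1976.

\bibitem{DP2} F. Dai and A. Prymak, {\it Optimal polynomial meshes exist on any multivariate convex domain}, Found. Comput. Math. {\bf 24} (2024), 989--1018.

\bibitem{D} K. M. Dyakonov, {\it Quasi-squares of pseudocontinuable functions}, arXiv preprint, 2019.

\bibitem{FLM} T. Figiel, J. Lindenstrauss and V. D. Milman, {\it The dimension of almost spherical sections of convex bodies}, Acta Math. {\bf 139} (1977), 53--94.

\bibitem{Gu} L. Gurvits, {\it Classical complexity and quantum entanglement}, J. Comput. System Sci. {\bf 69} (2004), 448--484.

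\bibitem{KKLT} B. Kashin, E. Kosov, I. Limonova and V. Temlyakov, {\it Sampling discretization and related problems}, J. Complexity {\bf 71} (2022), 101653.

\bibitem{K1} A. Kro\'o, {\it On optimal polynomial meshes}, J. Approx. Theory {\bf 163} (2011), 1107--1124.

\bibitem{K2} A. Kro\'o, {\it On the existence of optimal meshes in every convex domain on the plane}, J. Approx. Theory {\bf 238} (2019), 26--37.

\bibitem{LO} N. Lev and J. Ortega-Cerd\`a, {\it Equidistribution estimates for Fekete points on complex manifolds}, J. Eur. Math. Soc. {\bf 18} (2016), 425--464.

\bibitem{Le} D. R. Lewis, {\it Finite dimensional subspaces of $L_p$}, Studia Math. {\bf 63} (1978), 207--212.

\bibitem{Mac} F. S. Macaulay, {\it Some properties of enumeration in the theory of modular systems}, Proc. London Math. Soc. {\bf 26} (1927), 531--555.

\bibitem{MO} J. Marzo and J. Ortega-Cerd\`a, {\it Equidistribution of Fekete points on the sphere}, Constr. Approx. {\bf 32} (2010), 513--521.

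\bibitem{MT} G. Mastroianni and V. Totik, {\it Weighted polynomial inequalities with doubling and $A_\infty$ weights}, Constr. Approx. {\bf 16} (2000), 37--71.

\bibitem{MNW} H. N. Mhaskar, F. J. Narcowich and J. D. Ward, {\it Spherical Marcinkiewicz--Zygmund inequalities and positive quadrature}, Math. Comp. {\bf 70} (2001), 1113--1130.

\bibitem{S} G. Schechtman, {\it Tight embedding of subspaces of $L_p$ in $\ell_p^n$ for even $p$}, Proc. Amer. Math. Soc. {\bf 139} (2011), 4419--4421.

\bibitem{TV} T. Tao and V. Vu, {\it Additive combinatorics}, Cambridge Univ. Press, 2006.

\end{thebibliography}

\end{document}
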